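# A variational law for the eigenvalues of non-self-adjoint operators with a small random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sjöstrand proved that a small random potential makes the eigenvalues of a non-self-adjoint semiclassical operator obey Weyl's law, provided the operator equals its transpose. We determine the eigenvalue distribution without this symmetry, for elliptic operators of any order with Gevrey coefficients on a closed manifold of any dimension. A deterministic limit always exists. It is given by a variational problem over exponential weights and can differ from the Weyl law. We give a necessary and sufficient condition for the two to agree. We also prove the amoeba formula for non-Hermitian lattice operators with vanishing on-site disorder, in every dimension.

## 1. Introduction

### Previous results

Let $P$ be a non-self-adjoint semiclassical operator with principal symbol $p$. Hager [H], in dimension one, and Hager and Sjöstrand [HS], in general, showed that small random perturbations produce the Weyl law $(2\pi h)^{-n}p_*(dx\,d\xi)$. The perturbations in [HS] are nonlocal, so that work does not describe typical *differential* operators.

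Sjöstrand [S1, S2] proved the Weyl law for random potentials in all dimensions. He assumed $P^t=P$, which forces $p(x,-\xi)=p(x,\xi)$. He noted that some assumption is needed, since the spectrum of $hD+V(x)$ on the circle lies on a line. The same symmetry is assumed in the high-energy theorem [BS] and in Bertoni's recent theorem for quantized tori [B]; see [V] for a survey. To my knowledge, no general limit law was known without it.

A parallel problem concerns Toeplitz matrices on domains in $\mathbb Z^n$. For $n=1$ the limit is due to Schmidt–Spitzer and Hirschman [SS, Hi], and structured noise in the tridiagonal case is studied in [GS]. For $n\ge2$, Wang, Song and Wang [WSW] proposed that the limiting logarithmic potential is generically the minimum of the Ronkin function. I know of no earlier proof of this "amoeba formula".

### New results

Let $X$ be a closed connected real-analytic Riemannian manifold of dimension $n\geq 1$. In a finite analytic atlas let $P=\sum_{|\alpha|\le m}a_\alpha(x;h)(hD)^\alpha$, with $m\ge1$. We assume:

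* **(H1)** $a_\alpha=a_\alpha^0+O(h)$ in $C^\infty$. The symbol $p=\sum a_\alpha^0\xi^\alpha$ has leading part satisfying $|p_m|\ge|\xi|^m/C$, and there is a point $z_0\notin p(T^*X)$.
* **(H2)** For some $\nu>1$, $|\partial^\beta a_\alpha|\le C^{1+|\beta|}\beta!^\nu h^{-|\beta|}$ for all $\beta$.

(H1) is the setting of [S2] without symmetry. (H2) holds for uniformly analytic or Gevrey coefficients. Any operator satisfying (H1) satisfies (H2) after an $O(h^\infty)$ change of its coefficients, by Fourier truncation in charts with Gevrey cutoffs.

Let $e_1,\dots,e_d$ be the real orthonormal Laplace eigenfunctions with eigenvalues at most $h^{-2M}$. The random potential is $q=\delta\sum\alpha_je_j$. The $\alpha_j$ are independent, real or complex, and satisfy
$$|\alpha_j|\le1,\qquad \mathbb P(|\alpha_j-w|\le u)\le Cu\quad(w\in\mathbb C,\ u>0).\tag{1.1}$$

For $0\ne\eta\in T_x^*X$ and $\xi'\perp\eta$, let $y_1,\dots,y_m$ be the imaginary parts of the roots of $s\mapsto p(x,\xi'+s\eta/|\eta|)-z$. Put $R(x,0,z)=0$ and
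$$R(x,\eta,z)=\int\log\frac{|p(x,\xi+i\eta)-z|}{|p(x,\xi)-z|}\,d\xi=\pi\int_{\eta^\perp}\sum_{j=1}^m\Big(\big||\eta|-y_j\big|-|y_j|\Big)d\xi'.\tag{1.2}$$
In the first expression one integrates first along lines parallel to $\eta$. Define
$$F(z,\varphi)=\int_XR(x,d\varphi(x),z)\,dx,\qquad W(z)=\inf_{\varphi\in C^\infty(X;\mathbb R)}F(z,\varphi)\le0.$$

**Theorem A.** *There are $M_0,c_0>0$, depending only on $n,m,\nu$, with the following property. Let $M\ge M_0$ and $e^{-h^{-c_0}}\le\delta\le h^{2nM+4}$. Then*
$$\mu_p=p_*(dx\,d\xi)+\frac1{2\pi}\Delta W$$
*is a positive measure. For each $f\in C_c(\mathbb C)$ and all small $h$, with probability at least $1-e^{-h^{-c_0}}$,*
$$(2\pi h)^n\sum_{\lambda\in\operatorname{Spec}(P+q)}f(\lambda)=\int f\,d\mu_p+o(1).$$
*Eigenvalues are counted with algebraic multiplicity, and the bound $o(1)$ is deterministic.*

**Theorem B.** *Let $\Omega\subset\mathbb C$ be open, connected and not contained in $p(T^*X)$. Then $\mu_p$ equals the Weyl measure on $\Omega$ if and only if*
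$$\int_{T^*X}f(p)\,\varphi(x)\,\{\operatorname{Re}p,\operatorname{Im}p\}\,dx\,d\xi=0\quad\text{for all }f\in C_c(\Omega),\ \varphi\in C^\infty(X).\tag{1.3}$$

Here are three examples, with $\Omega=\mathbb C$.

1. If $p$ is even in $\xi$, the bracket is odd and the Weyl law holds. It also holds for $p=|\xi-A(x)|^2+V(x)$ with any real magnetic potential $A$ and complex $V$, since the bracket is then odd in $\xi-A$.
2. Let $P=-h^2\Delta+2h\,v\cdot\nabla$, with $v$ a real vector field and $n\ge2$. The bracket is $4\langle\nabla_\xi v,\xi\rangle$. Averaging over the orthogonal maps fixing $v(x)$ shows that the Weyl law holds *if and only if* $\operatorname{div}v=0$ and $v\cdot\nabla|v|^2=0$.
3. For $hD+V$ on $\mathbb R/2\pi\mathbb Z$, one finds $W=\pi|\int\operatorname{Im}(V-z)|-\pi\int|\operatorname{Im}(V-z)|$. The second term cancels the Weyl measure. The first gives the line in Sjöstrand's counterexample.

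For the lattice problem, let $p(w)=\sum_{k\in\mathcal K}c_kw^k$ with all $c_k\neq0$, where the finite set $\mathcal K$ generates $\mathbb Z^n$ as a semigroup. Let $\mathcal O\subset\mathbb R^n$ be a bounded Lipschitz domain. Put $E_N=N\mathcal O\cap\mathbb Z^n$ and $T_N=(c_{x-y})_{x,y\in E_N}$.

**Theorem C.** *Let $a>0$, and let the $\alpha_x$ be independent and satisfy (1.1). Almost surely, the empirical eigenvalue distribution of $T_N+N^{-a}\operatorname{diag}(\alpha_x)$ converges weakly to $\frac1{2\pi}\Delta\Phi$, where*
$$\Phi(z)=\min_{\eta\in\mathbb R^n}\int_{[0,2\pi]^n}\log|p(e^{\eta+i\xi})-z|\,\frac{d\xi}{(2\pi)^n}.$$

Unlike [S1, S2], Theorem A gives no rate of convergence. I do not know whether (H2) can be removed.

### Method and conventions

Conjugation by $e^{\varphi/h}$ preserves potentials and spectra. This is the imaginary gauge transformation of Hatano and Nelson [HN], and it gives an upper bound for the spectral determinant. The difficulty is to show that the best such bound is attained. We construct a rough weight in which the resolvent is polynomially bounded, and then smooth that weight using convexity.

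The first step combines rank-one averaging, as in [AM], with diagonal scaling, as in [D]. Passing from one good potential to most potentials by complex analysis is an idea of [S1].

Throughout, $z$ lies in a fixed disc containing $z_0$, and $h$ is small. Constants $C,c>0$ may change from line to line. We write $\{f,g\}=f_\xi\cdot g_x-f_x\cdot g_\xi$.

## 2. Two tools

**Lemma 2.1.** *Let $A,\Gamma$ be $N\times N$ matrices. Let $\omega$ be diagonal, with independent entries satisfying $\mathbb P(|\omega_j-w|\le u)\le u/\delta$ for all $w,u$. Suppose $\det(A+\Gamma\omega)$ is not the zero polynomial. Let $Y=(A+\Gamma\omega)^{-1}$ have rows $Y_i$, and put $H=Y\Gamma$ and $\theta_i=-\log\|Y_i\|$. Then for every $K>0$,*
$$\mathbb P\big(\|e^\theta He^{-\theta}\|>2NK\big)\le 2N^2/(\delta K).$$

*Proof.* The inverse exists almost surely, and $\partial_{\omega_j}Y_i=-H_{ij}Y_j$. Hence
$$|H_{ij}|e^{\theta_i-\theta_j}=\|\partial_{\omega_j}Y_i\|/\|Y_i\|.$$
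By Cramer's rule, $Y_i$ is a vector divided by a scalar, both affine in $\omega_j$. An affine function $u+\omega_ju'$ satisfies $\|u+\omega_ju'\|\ge|\omega_j-w|\,\|u'\|$ for some $w$ independent of $\omega_j$. So each of these $N^2+N$ logarithmic derivatives exceeds $K$ with probability at most $1/(\delta K)$. Outside these events, all entries of $e^\theta He^{-\theta}$ have modulus at most $2K$. ∎

Fix a smooth convex function $g$ with $g(s)=\max(s,0)$ for $|s|\ge1$. Put $\chi(s)=g'(-\frac12\log s)$, which equals $1$ near $0$ and vanishes for large $s$. For a compact operator $B$ with singular values $s_j$, define
$$S(B)=\sum_jg(\log s_j),\qquad\Pi_+=g'(\tfrac12\log BB^*),\qquad\Pi_-=g'(\tfrac12\log B^*B).$$
The operators $\Pi_\pm$ have finite rank and equal traces. Call $B'$ *$\zeta$-close* to $B$ if its graph is the image of the graph of $B$ under an operator $1+O(\zeta)$.

**Lemma 2.2.**

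1. *For bounded self-adjoint $\theta_1,\theta_2$, the function $s\mapsto S(e^{s\theta_1}Be^{s\theta_2})$ is convex. Its derivative at $0$ is $\operatorname{tr}(\theta_1\Pi_++\theta_2\Pi_-)$.*
2. *Replacing $B$ by a $\zeta$-close operator changes $(1+B^*B)^{-1}$, $\Pi_\pm$ and $(1-\Pi_+)B$ by $O(\zeta)$ in norm.*
3. *Let $B,\omega$ be $N\times N$ with $\|\omega\|\le1/(2N)$, and suppose $H=(1+B\omega)^{-1}B$ exists. Then $H$ is $\|\omega\|$-close to $B$, and $S(H)=S(B)-\log|\det(1+B\omega)|+O(1)$.*

*Proof.* (1) The three-lines theorem, applied to $\wedge^l(e^{s\theta_1}Be^{s\theta_2})$, shows that $\sum_{j\le l}\log s_j$ is convex in $s$. Let $g^*$ be the Legendre transform of $g$. Then $S$ is the supremum of $\sum(c_j\log s_j-g^*(c_j))$ over finite decreasing sequences in $[0,1]$. Each of these sums is convex by Abel summation. The derivative follows from first-order perturbation theory.

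(2) The orthogonal projection onto the graph changes by $O(\zeta)$. Its blocks include $(1+B^*B)^{-1}$, $B(1+B^*B)^{-1}$ and $1-(1+BB^*)^{-1}$. Smooth functions on $[0,1]$ are operator Lipschitz, which gives the claim.

(3) The map $(u,v)\mapsto(u+\omega v,v)$ sends the graph of $B$ to that of $H$. Comparing volumes gives
$$|\det(1+\omega B)|^2\det(1+H^*H)=e^{O(N\|\omega\|)}\det(1+B^*B).$$
Moreover, $S(B)-\frac12\log\det(1+B^*B)$ is the trace of a function of $(1+B^*B)^{-1}$ that is smooth on $[0,1]$. It therefore changes by $O(N\|\omega\|)$. ∎

## 3. Proof of Theorem C

Fix $z$, and write $E=E_N$ and $\delta=N^{-a}$. For a finite set $Z\subset\mathbb Z^n$ and $\theta:Z\to\mathbb R$, let $A=(c_{x-y})_{x,y\in Z}-z$ and $A_\theta=e^\theta Ae^{-\theta}$. Put $f_Z(\theta,t)=\frac12\log\det(t^2+A_\theta^*A_\theta)$. By Cauchy–Binet,
$$e^{2f_Z}=\sum_{|I|=|J|}t^{2(|Z|-|I|)}|\det A_{IJ}|^2\,e^{2\sum_I\theta-2\sum_J\theta}.$$
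So $f_Z$ is convex in $(\theta,\log t)$ and $1$-Lipschitz in $\theta\in\ell^1$. The quantity $f_Z-|Z|\log t$ increases with $Z$. It is additive over sets farther apart than the range of $\mathcal K$.

Let $\mathcal R_t(\eta)\ge\Phi$ be the mean over $\xi$ of $\frac12\log(t^2+|p(e^{\eta+i\xi})-z|^2)$. For a cube $Z$ of large side $l$ and $t\le\frac12$,
$$f_Z(\eta\cdot x,t)=l^n\mathcal R_t(\eta)+O\big(l^{n-1}(|\eta|+\log\tfrac1t)\big).\tag{3.1}$$
Indeed, imposing twisted periodic boundary conditions changes the matrix by rank $O(l^{n-1})$, and all norms are at most $Ce^{C|\eta|}$. Interlacing and averaging over the twist give (3.1).

We claim that for $\sqrt\delta\le t\le e\sqrt\delta$,
$$\inf_\theta f_E(\theta,t)=|E|\big(\Phi+O(N^{-c})\big).\tag{3.2}$$

*Upper bound.* The origin is interior to the convex hull of $\mathcal K$, so the minimum defining $\Phi$ is attained at some $\eta$. Sublevel sets of a nonzero trigonometric polynomial have polynomially small measure, so $\mathcal R_t(\eta)=\Phi+O(t^c)$. Cut $E$ into cubes of side $l=\lfloor N^{1/2}\rfloor$, at the cost of a change of rank $O(N^{n-1/2})$. Then apply (3.1).

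*Lower bound.* We may assume $f_E(\theta,t)\le C|E|$. The columns of $A_\theta$ indexed by a coset of a sufficiently sparse sublattice are orthogonal. Restricting to each coset in turn gives
$$\sum_{k\in\mathcal K}\ \sum_{x,\,x+k\in E}\big(\theta(x+k)-\theta(x)\big)_+\le C|E|\log N.$$
By the semigroup assumption, this bounds the $\ell^1$ norm of the discrete gradient $\nabla\theta$ outside a boundary layer of bounded width.

Let $\bar\theta$ be the average of the translates of $\theta$ by $\{1,\dots,l\}^n$. Define it on the set $E'$ obtained by removing a boundary layer of width $Cl$. Then
$$\|\nabla\bar\theta\|_1+l\|\nabla^2\bar\theta\|_1\le C|E|\log N,\qquad f_{E'}(\bar\theta,t)\le f_E(\theta,t)+C|E|N^{-1/2}\log N.$$
The second inequality follows from convexity and monotonicity in $Z$.

Pack $E'$ with cubes $Z$ of side $l'=\lfloor N^{1/6}\rfloor$, separated by gaps of bounded width exceeding the range of $\mathcal K$. By Poincaré's inequality, $\bar\theta$ is within $Cl'^2\|\nabla^2\bar\theta\|_{\ell^1(Z)}$ of an affine function in $\ell^1(Z)$. The slope of that function is the mean of $\nabla\bar\theta$ on $Z$. Summing (3.1) over the cubes gives
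$$f_{E'}(\bar\theta,t)\ge|E|\big(\Phi-CN^{-1/6}\log N\big).$$
This proves (3.2).

Now add the noise to $A$, and let $\phi(t)$ be the corresponding infimum over $\theta$. The noise commutes with $e^\theta$, so it changes $f_E$ by $O(|E|\delta/t)$. Thus $\phi$ also satisfies (3.2). Since $\phi$ is convex in $\log t$, we get $\phi(N^{-b})\ge|E|(\Phi-o(1))$ for each fixed $b>a/2$.

Apply Lemma 2.1 with $\Gamma=1$. For $b$ large, with probability at least $1-N^{-2}$,
$$\phi(N^{-b})-1\le\log|\det(T_N+\delta\operatorname{diag}\alpha-z)|\le\phi(\sqrt\delta).$$
By Borel–Cantelli and Fubini, almost surely the normalized logarithmic potentials converge to $\Phi$ for almost every $z$. The spectra are uniformly bounded, so the convergence also holds in $L^1_{\rm loc}$. Taking Laplacians proves the theorem. ∎

## 4. The variational problem and Theorem B

**Lemma 4.1.** *The function $s\mapsto R(x,s\eta,z)$ is convex on $s\ge0$, and*
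$$c|\eta|^n-C\le R\le C\langle\eta\rangle^n,\qquad|R(x,\eta,z)-R(x,\eta,z')|\le C\langle\eta\rangle^n|z-z'|^{1/m}.$$
*In particular, $W$ is finite and continuous.*

*Proof.* Convexity is visible in (1.2). The roots are uniformly $1/m$-Hölder in $z$. This settles the case $n=1$.

Let $n\ge2$. On each fibre, $p-z_0$ has a continuous argument. Its radial limit $\vartheta_\infty$ is an argument of $p_m$ on the unit sphere. The function $\vartheta_\infty(\xi)-\vartheta_\infty(-\xi)$ is continuous, odd and valued in $\pi\mathbb Z$, so it vanishes. Therefore
$$\int_\ell d\arg(p-z_0)=0\quad\text{for every line }\ell\subset T^*_xX.\tag{4.1}$$

For $|\xi'|\ge C$, ellipticity gives $|y_j|\asymp|\xi'|$, and (4.1) shows that exactly half of the $y_j$ are positive. The sum in (1.2) then equals $2\sum_{y_j>0}(|\eta|-y_j)_+$. For $|\xi'|\le C$ it equals $m|\eta|+O(1)$. The estimates follow. ∎

Given smooth functions $\varphi$ and $\tau>0$ on $X$, set
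$$a(x,\xi)=\big(p(x,\xi+id\varphi)-z\big)/\tau.$$
Choose a smooth real function $\vartheta$ that equals the principal argument of $a/(p-z_0)$ for large $\xi$. The one-form
$$\Theta=(\chi(|a|^2)-1)\,d\arg a+d\arg(p-z_0)+d\vartheta$$
is smooth and compactly supported on $T^*X$. Define the *current* $J=J_{\varphi,\tau}$ by
$$J_l=\int\Theta(\partial_{\xi_l})\,d\xi.$$
It is a vector density independent of $\vartheta$, and its construction commutes with diffeomorphisms of $X$. Since $d\Theta=d\chi(|a|^2)\wedge d\arg a$,
$$\int\{\chi(|a|^2),\arg a\}\,d\xi=-\operatorname{div}J.\tag{4.2}$$

Define $F_\tau$ like $F$, with $\log|w|$ replaced by $\ell_\tau(w)=\log|w|+g(\log(\tau/|w|))$. Then
$$F_\tau(z,\varphi)=\int_0^1\!\!\int_XJ_{s\varphi,\tau}\cdot d\varphi\;ds.\tag{4.3}$$
To see this, let $\eta=d\varphi$ and form $a$ with $s\varphi$. The Cauchy–Riemann equations give
$$\partial_s\ell_\tau\big(p(x,\xi+is\eta)-z\big)=(\chi(|a|^2)-1)\,\eta\cdot\partial_\xi\arg a.$$
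For $n\geq 2$, the other two terms of $\Theta$ integrate to zero along each line parallel to $\eta$, by (4.1). For $n=1$ they contribute a constant times $\int_Xd\varphi=0$.

*Proof of Theorem B.* Take $\tau$ constant. The function $f_\tau(w)=-\chi'(|w|^2/\tau^2)/(\pi\tau^2)$ is a probability density, and $\ell_\tau=\log|\cdot|*f_\tau$. Hence $F_\tau=F*f_\tau$ in the variable $z$. By (4.2) and (4.3),
$$\partial_sF_\tau(z,s\varphi)\big|_{s=0}=-2\pi\int f_\tau(p-z)\,\varphi\,\{\operatorname{Re}p,\operatorname{Im}p\}\,dx\,d\xi.$$
By convexity on rays, these derivatives vanish for all $\varphi$ exactly when $F_\tau(z,\cdot)\ge0$. Letting $\tau\to0$ shows that, on any open set, (1.3) is equivalent to $W=0$.

In particular $W=0$ outside $p(T^*X)$. If $\Delta W=0$ on $\Omega$, then $W\le0$ and the maximum principle force $W=0$ on $\Omega$. The converse is clear. ∎

## 5. Smooth weights

Put $G_0=(P-z_0)^{-1}$ and $k=n+2$. For $q\in L^\infty(X)$ define the regularized determinant
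$$D(z,q)=\det{}_k\big(1+(q+z_0-z)G_0\big).$$
We use the following standard facts [Si, Ch. 9]. The function $D$ is entire. On bounded sets, $\log|D|\le C\|G_0\|_k^k\le Ch^{-n}$, where $\|\cdot\|_k$ is the Schatten norm. Its logarithmic derivative in the direction $v\in L^\infty$ is
$$\operatorname{tr}\big[v\big((P+q-z)^{-1}-E_q\big)\big],\qquad E_q=G_0\sum_{j=0}^{k-2}\big(-(q+z_0-z)G_0\big)^j.\tag{5.1}$$
Its zeros in $z$ are thus the eigenvalues of $P+q$, with multiplicity. Its classical counterpart is
$$U(z)=\int\Big(\log|1-w|+\operatorname{Re}\sum_{j=1}^{k-1}\frac{w^j}j\Big)dx\,d\xi,\qquad w=\frac{z-z_0}{p-z_0}.$$
The function $U$ is continuous, and $\Delta U=2\pi p_*(dx\,d\xi)$.

Fix a small $\epsilon_0=\epsilon_0(n,m)>0$ and set
$$j_*=\lceil4(n+2)/\epsilon_0\rceil,\qquad t=h^{\epsilon_0/(8j_*)},\qquad\varepsilon_h=t^{1/m}\log\tfrac1h.$$
A pair of smooth real functions $(\varphi,b)$ is *admissible* at frequency $L\in[1,h^{-2\epsilon_0}]$ if
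$$1\le b\le CL,\qquad\|b\|_{L^n}\le C,\qquad|\partial^\alpha d\varphi|+|\partial^\alpha b|\le C_\alpha L^{|\alpha|}b\quad\text{for all }\alpha.$$
All estimates below are uniform over pairs with given constants. Adding a constant to $\varphi$ changes nothing, so we may assume $|\varphi|\le CL$.

For such a pair put $\tau=tb^m$ and
$$Q=\tau^{-1}e^{\varphi/h}(P+q-z)e^{-\varphi/h},\qquad B=Q^{-1},\qquad\mathcal S_q(\varphi,b)=(2\pi h)^nS(B).$$
Here $\Pi_+=\chi(Q^*Q)$ and $\Pi_-=\chi(QQ^*)$. These make sense even when $Q$ is not invertible. For $q=0$ define the density
$$\varrho=(2\pi h)^nh^{-1}(\Pi_+-\Pi_-)(x,x).$$
It has integral zero. By Lemma 2.2(1), it is the gradient of the convex function $\varphi\mapsto\mathcal S_0(\varphi,b)$.

**Proposition 5.1.** *Let $(\varphi,b)$ be admissible. For $q=0$:*

* (a) *$Q$ has at most $Ct^{1/m}h^{-n}$ singular values in $[0,e^2]$.*
* (b) *$\varrho=-\operatorname{div}J_{\varphi,\tau}+O_{L^\infty}(h^{1/2})$.*
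* (c) *$\|\varrho\|_{W^{j,1}}\le C_jh^{-1}(L/t^2)^j$ for every $j\geq0$.*

*For $\|q\|_\infty\le h^2$ and $D(z,q)\ne0$,*
$$(2\pi h)^n\log|D(z,q)|+\mathcal S_q(\varphi,b)=U(z)+F(z,\varphi)+O(\varepsilon_h).\tag{5.2}$$

*Proof.* For $q=0$ we have $tQ=\sum c_\alpha b^{-|\alpha|}(hD)^\alpha$, where $|\partial^\beta c_\alpha|\le C_\beta L^{|\beta|}$ and the leading part is uniformly elliptic. Sum the rescaled elliptic estimates on balls of radius $h/b(x)$. This gives
$$\|u\|_b:=\sum_{j\le m}\|b^{-j}(h\nabla)^ju\|\le C(\|Qu\|+\|u\|),\tag{5.3}$$
and the same estimate for $Q^*$. Scaling $\xi$ by $b$ and factoring the polynomial in one variable gives
$$\operatorname{vol}\{\xi:|a|\le u\}\le Cb^n(tu)^{1/m}\qquad(0<u\le C).\tag{5.4}$$

*Proof of (a) and (b).* We use the semiclassical functional calculus, constructed from a finite-order resolvent parametrix and the Helffer–Sjöstrand formula [DS, Ch. 8–9]. Its remainder bounds are polynomial in finitely many coefficient seminorms and in the inverse ellipticity constant. Here they lose a factor $h^{-C\epsilon_0}$, with $C=C(n,m)$. We choose $\epsilon_0<1/100$ so that this loss is at most $h^{-1/4}$.

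The trace formula for a cutoff equal to $1$ on $[0,e^4]$, together with (5.4), gives (a).

The operators $Q^*Q$ and $QQ^*$ both have principal symbol $|a|^2$. Their difference has leading symbol $\frac hi\{\bar a,a\}$. So $\Pi_+-\Pi_-$ has leading symbol
$$\tfrac hi\chi'(|a|^2)\{\bar a,a\}=h\{\chi(|a|^2),\arg a\}.$$
Restricting the kernel to the diagonal and using (4.2) gives (b).

*Proof of (c).* Let $T$ be $Q^*Q$ or $QQ^*$, and let $H_b$ be $H^m$ with the norm $\|\cdot\|_b$. A $j$-fold commutator of $T$ with fixed vector fields maps $H_b\to H_b^*$ with norm $O(L^j/t^2)$. By (5.3), $(w-T)^{-1}:H_b^*\to H_b$ has norm $O(1/|\operatorname{Im}w|)$ for bounded $w$.

The Helffer–Sjöstrand formula now bounds the $j$-fold commutators of $\chi(T)$ by $C_j(L/t^2)^j$ in operator norm. By (a), their ranks are $O(2^jh^{-n})$. The trace norm dominates the $L^1$ norm of the diagonal. The diagonals of these commutators are the Lie derivatives of the density $\chi(T)(x,x)$. This proves (c).

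*Proof of (5.2).* First take $(\varphi,b)=(0,1)$. Put $V=q+z_0-z$ and $A_s=P-z_0+sV$. Move $s$ from $0$ to $1$ along a complex path of length at most $2$ on which $A_s$ is invertible. At $s=0$, both $\log|D|$ and $S$ vanish.

We have $dS=-\operatorname{Re}\operatorname{tr}(\Pi_+A_s^{-1}V\,ds)$. Together with (5.1), this gives $d(\log|D|+S)=\operatorname{Re}\operatorname{tr}(VY_s\,ds)$, where
$$Y_s=(1-\Pi_+)A_s^{-1}(-sVG_0)^{k-1}-\Pi_+G_0\sum_{j=0}^{k-2}(-sVG_0)^j.$$
Setting $q=0$ moves the graph of $Q$ by $O(h^2/t)$. By Lemma 2.2(2) and Hölder's inequality for Schatten norms, it changes this trace by $O(h^{2-n}t^{-2})$.

For $q=0$, the operator $(1-\Pi_+)A_s^{-1}$ is a smooth function of $A_s^*A_s$ times $A_s^*$. So $Y_s$ is pseudodifferential of order less than $-n$. Integrating its principal symbol over phase space and along the path shows that the left side of (5.2) equals
$$U(z)+\int g\big(\log(t/|p-z|)\big)\,dx\,d\xi+O(h^{1/2}).$$
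By (5.4), the integral is $O(t^{1/m})$.

Next deform $(0,1)$ to $(0,b)$ through $(0,b^s)$. By Lemma 2.2(1) and (a), this changes $\mathcal S_q$ by $O(\varepsilon_h)$.

Finally deform through $(s\varphi,b)$. By Lemma 2.2(2), the potential $q$ changes the gradient $\varrho$ by $O(h/t)$ in $L^1$. By (b) and (4.3), the increment of $\mathcal S_q$ is $F_\tau(z,\varphi)+O(h^{1/2}L)$. Since $F_\tau-F=O(t^{1/m})$ by (5.4), this proves (5.2). ∎

## 6. A rough weight

Put $\mathcal N=h^{-n-1}$. Call $z$ *good* if $\log|D(z,0)|\ge-\mathcal N$. In Sections 6 and 7, $z$ is good and $G=(P-z)^{-1}$. By (5.2), $S(tG)\le2\mathcal N$, so
$$\|{\wedge^l}G\|\le e^{2\mathcal N}t^{-l}\quad\text{for all }l.\tag{6.1}$$
Let $\rho=h^{2nM+4}$ and define
$$\mathfrak m=\max_{|w_j|\le\rho}\Big|D\Big(z,\sum_{j=1}^d w_je_j\Big)\Big|,\qquad\mathfrak m_0=\mathfrak m/|D(z,0)|\ge1.$$
Our aim is a lower bound for $\mathfrak m$.

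### Reduction to a matrix

Let $r=h^{M_1}$, where $M_1\ge2$ will be fixed below. Choose a maximal $r$-separated set $x_1,\dots,x_N$ in $X$. Its Voronoi cells $C_i$ satisfy $O_i:=B(x_i,r/2)\subset C_i\subset\overline{B(x_i,r)}$.

Call a function on $B(x_i,r/10)$, or on a product of two such balls, *$K$-regular* if
$$|\partial^\beta u|\le KC^{|\beta|}\beta!^\nu r^{-|\beta|}\quad\text{for all }\beta.$$

We use the interior Gevrey estimate [LM, Ch. 8]. If an elliptic operator on the unit ball has Gevrey-$\nu$ coefficients, its null solutions satisfy $|\partial^\beta u|\le C^{1+|\beta|}\beta!^\nu\|u\|_{L^2}$ on the half ball. The constant depends only on the ellipticity and Gevrey bounds.

By (H2), this applies uniformly to $P-z$ and its transpose on $O_i$, after rescaling. Applying it in each variable shows that the kernel of $G$ is $e^{3\mathcal N}$-regular near $(x_i,x_j)$ for $i\ne j$.

Let $y$ denote normal coordinates at $x_i$ divided by $r$. Fix a real Gevrey-$\nu$ function $\phi$ supported in $|y|<1/10$, with $\phi(0)=1$. Define $v_i$ by
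$$v_i\,dx=\phi(y)\prod_{l=1}^n\frac{\sin(\lambda y_l)}{\pi y_l}\,dy,\qquad\lambda=\mathcal N^{3\nu}.$$
Then $|v_i|\le C\lambda^nr^{-n}$. If $u$ is $K$-regular, the Fourier transform of $\phi u$ is $O(Ke^{-c|\xi|^{1/\nu}})$. Fourier inversion therefore gives
$$\Big|\int v_iu\,dx-u(x_i)\Big|\le CKe^{-c\mathcal N^3}.\tag{6.2}$$
Also $\|\Delta^jv_i\|\le h^{-C}(C\lambda/r)^{2j}(2j)!^\nu$. So once $M_1$ is fixed, we can choose $M_0\geq1$ such that each $v_i$ is within $e^{-\mathcal N^3}$, in $L^\infty$, of its projection onto the span of $e_1,\dots,e_d$.

Define
$$\iota u=\sum_i1_{C_i}\int v_iu\,dx,\qquad\hat G=\iota G\iota^*.$$
We regard $\hat G$ as a matrix in the orthonormal basis $|C_i|^{-1/2}1_{C_i}$. The bound on $v_i$, (6.2) with $u=1$, and Poincaré's inequality give
$$\|\iota\|\le C\lambda^n,\qquad\|(\iota-1)u\|\le Cr\lambda^n\|u\|_{H^1}.\tag{6.3}$$

**Lemma 6.1.** *There is $C'$ such that $|\det(1+\hat G\omega)|\le C\mathfrak m_0$ for all diagonal $\omega$ with $\|\omega\|\le h^{C'}$.*

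*Proof.* Put $\Gamma_{ij}=\int v_iGv_j\,dx$ and $Z(w)=D(z,\sum w_iv_i)/D(z,0)$. For a set $I$ of indices write $\partial_I=\prod_{i\in I}\partial_{w_i}$ and $w^I=\prod_{i\in I}w_i$. We claim that for $1\le l=|I|\le\mathcal N$,
$$\partial_I\log Z(0)=(-1)^{l-1}\sum\Gamma_{i_1i_2}\cdots\Gamma_{i_li_1}+c_I+O(e^{-c\mathcal N^3}).\tag{6.4}$$
The sum is over cyclic orderings of $I$. The numbers $c_I$ satisfy $|c_I|\le h^{-C}$, and $c_I=0$ for $l\ge k$.

For $l\ge2$, differentiate (5.1). The supports of the $v_i$ are separated by at least $r/2$. So for $i\ne j$ the operators $v_iGv_j$ and $v_iG_0^sv_j$, $1\le s\le k$, are smoothing, and the latter have trace norm at most $h^{-C}$. The terms coming from $E_q$ give $c_I$. The remaining terms are, up to the sign $(-1)^{l-1}$, the cyclic integrals
$$\int\prod_{s=1}^lv_{i_s}(y_s)\,G(y_s,y_{s+1})\,dy,\qquad y_{l+1}=y_1.$$
Apply (6.2) in one variable at a time. Both this integral and $\prod\Gamma_{i_si_{s+1}}$ equal $\prod G(x_{i_s},x_{i_{s+1}})+O(e^{C\mathcal N^2-c\mathcal N^3})$. This proves (6.4) for $l\ge2$.

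For $I=\{i\}$, let $G'=(P-z_0+(z_0-z)1_{O_i})^{-1}$. It is uniformly bounded, because $\|1_{O_i}G_0\|\to0$ by Sobolev embedding. The kernel of $G-G'$ solves both homogeneous equations on $O_i\times O_i$, so it is $e^{3\mathcal N}$-regular. By (6.2),
$$\int v_i(x)(G-G')(x,x)\,dx=\int v_i\,(G-G')v_i\,dx+O(1)=\Gamma_{ii}+O(h^{-C}).$$
On $O_i$ we have $(P-z)(G'-E_0)=((z-z_0)G_0)^{k-1}$. By elliptic regularity, $v_i(G'-E_0):L^2\to H^{n+1}$ has norm at most $h^{-C}$. Its trace is therefore polynomially bounded. This proves (6.4) for $l=1$.

Set $\tilde Z(w)=Z(w)\exp(-\sum c_Iw^I)$. Exponentiate (6.4) and decompose permutations into cycles. This gives
$$\partial_I\tilde Z(0)=\det\Gamma_{II}+O(1)\qquad(|I|\le\mathcal N).$$

Let $\rho'$ be a sufficiently high power of $h$. Replacing each $v_i$ by its projection shows that $|\tilde Z|\le C\mathfrak m_0$ on the polydisc of radius $\rho'$. Since $|\det\hat G_{II}|\le|\det\Gamma_{II}|$, Cauchy's inequality gives
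$$\rho'^{|I|}|\det\hat G_{II}|\le C\mathfrak m_0\qquad(|I|\le\mathcal N).$$
For $|I|>\mathcal N$ the same bound follows from (6.1) and (6.3). Finally, sum the expansion $\det(1+\hat G\omega)=\sum_I\omega^I\det\hat G_{II}$ with $\|\omega\|\le\rho'/N$. ∎

### A supporting-plane inequality

**Lemma 6.2.** *There is a real function $\psi$ with $\|\psi\|_\infty\le\mathcal N$ such that every admissible pair satisfies*
$$\mathcal S_0(\varphi,b)+\int(\psi-\varphi)\,\varrho\le(2\pi h)^n\log\mathfrak m_0+C\varepsilon_h.\tag{6.5}$$

*Proof. Step 1: choice of $\psi$.* Let the $\omega_i$ be independent and uniform on a circle about $0$ whose radius is a sufficiently high power of $h$. Put $f=\det(1+\hat G\omega)$. By (6.1) and (6.3),
$$\prod_j\big(1+\|\omega\|s_j(\hat G)\big)\le e^{3\mathcal N}.$$
This bounds both $|f|$ and the norm of the adjugate of $1+\hat G\omega$. Subharmonicity gives $\mathbb E\log|f|\ge0$, so $|f|\ge e^{-3\mathcal N}$ with probability at least $\frac12$.

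By Lemma 2.1 with $A=1$, we can therefore fix $\omega$ and a step function $\theta$ such that $H=(1+\hat G\omega)^{-1}\hat G$ satisfies
$$\|e^\theta He^{-\theta}\|\le K:=h^{-C},\qquad|\theta|\le6\mathcal N.$$
Set $\psi=h\theta$.

*Step 2: comparison with $B$.* Given an admissible pair, let $\bar\varphi,\bar\tau$ be the step functions with values $\varphi(x_i),\tau(x_i)$ on $C_i$. Then
$$\hat B:=e^{\bar\varphi/h}\hat Ge^{-\bar\varphi/h}\bar\tau=\iota_1B\iota_2^*,$$
where $\iota_1=e^{\bar\varphi/h}\iota e^{-\varphi/h}$ and $\iota_2=\bar\tau e^{-\bar\varphi/h}\iota e^{\varphi/h}\tau^{-1}$. Both $\iota_1$ and $\iota_2$ satisfy (6.3), with an extra factor of at most $h^{-2}$.

Split $B=B_>+B_\le$ according to whether the singular values exceed $1$. Let $\pi_+$ and $\pi_-$ be the projections onto the ranges of $B_>$ and $B_>^*$. By (5.3), the operators $\pi_\pm$, $B_\le$ and $B_\le^*$ map $L^2\to H^1$ with norm $O(h^{-2})$. Put $T_1=(\iota_1-1)\pi_+$ and $T_2=\pi_-(\iota_2^*-1)$. Then
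$$\hat B=(1+T_1)B(1+T_2)+T_3,\qquad\|T_j\|\le rh^{-C_1}\quad(j=1,2,3),$$
with $C_1=C_1(n,\nu)$ independent of $M_1$. We now fix $M_1$ so that $rh^{-C_1}\le\mathcal N^{-3}$.

It follows that $\hat B$ is $\mathcal N^{-3}$-close to $B$, and that $|s_j(\hat B)-s_j(B)|\le C\mathcal N^{-3}(1+s_j(B))$. By Proposition 5.1(a), $S(\hat B)=S(B)+O(1)$.

Next put
$$\hat H=e^{\bar\varphi/h}He^{-\bar\varphi/h}\bar\tau=(1+\hat B\,\omega/\bar\tau)^{-1}\hat B.$$
Lemmas 2.2(3) and 6.1 give
$$S(\hat H)\ge S(B)-\log\mathfrak m_0-C.$$
By Lemma 2.2(2) and Proposition 5.1(a), the operators $\Pi_\pm(\hat H)$ have rank $O(t^{1/m}h^{-n})$. They differ from $\Pi_\pm(B)$ by $O(h^{-n}\mathcal N^{-3})$ in trace norm.

*Step 3: convexity.* Take $\theta_1=(\psi-\bar\varphi)/h$ and $\theta_2=-\theta_1-\log(eK\bar\tau)$. Then $e^{\theta_1}\hat He^{\theta_2}=e^\theta He^{-\theta}/(eK)$ has norm at most $1/e$, so $S$ vanishes on it. Lemma 2.2(1) yields
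$$0\ge S(\hat H)+\operatorname{tr}\big[\theta_1(\Pi_+-\Pi_-)(\hat H)\big]-\operatorname{tr}\big[\log(eK\bar\tau)\,\Pi_-(\hat H)\big].$$
The last trace is $O(\varepsilon_hh^{-n})$. In the other trace we may replace $\hat H$ by $B$ and $\bar\varphi$ by $\varphi$, with error $O(1)$. Multiplying by $(2\pi h)^n$ gives (6.5). ∎

## 7. Smoothing the weight

If $\psi$ were admissible, we would take $\varphi=\psi$ in (6.5). Instead we average (6.5) over small displacements of a mollification of $\psi$.

**Proposition 7.1.** *Some admissible pair satisfies $\mathcal S_0(\varphi,b)\le(2\pi h)^n\log\mathfrak m_0+C\varepsilon_h$. Its admissibility constants are independent of $h$ and $z$.*

*Proof.* Choose finitely many smooth vector fields $X_l$ spanning every tangent space. Let $Y$ be a random vector with a smooth compactly supported density. For small $\sigma$, let $\kappa$ be the time-one flow of $\sigma\sum Y_lX_l$, and put
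$$\mathcal M_\sigma u=\mathbb E\,(u\circ\kappa).$$
Because the fields span, $\mathcal M_\sigma$ has a smooth kernel supported within $C\sigma$ of the diagonal, whose $j$-th derivatives are $O(\sigma^{-n-j})$. Also
$$\|d\mathcal M_\sigma u\|_{L^n}\le C\|du\|_{L^n},\qquad\|(1-\mathcal M_\sigma^*)f\|_{W^{j,1}}\le C_j\sigma\|f\|_{W^{j+1,1}}.\tag{7.1}$$

*Step 1: choice of scale.* For $0\le j\le j_*$ let $\sigma_j=h^{\epsilon_0}t^{4j}$ and $A_j=1+\|d\mathcal M_{\sigma_j}\psi\|_{L^n}$. Since $1\le A_j\le h^{-n-2}$, some $j<j_*$ satisfies $A_{j+1}\le h^{-\epsilon_0/4}A_j$. Fix this $j$, and put $\sigma=\sigma_j$ and $L=1/(\sigma t)\le h^{-2\epsilon_0}$.

For a large fixed integer $l$, define $\Psi=\psi-(1-\mathcal M_{\sigma_{j+1}})^l\psi$. This is a polynomial in $\mathcal M_{\sigma_{j+1}}$, without constant term, applied to $\psi$. So (7.1) gives
$$\|d\Psi\|_{L^n}\le CA_{j+1},\qquad\Big|\int(\psi-\Psi)f\Big|\le C\mathcal N(\sigma t^4)^l\|f\|_{W^{l,1}}.$$
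Apply the second bound to the kernel of $\mathcal M_\sigma$, and to $\varrho$ using Proposition 5.1(c). For $l$ large we obtain
$$\|\mathcal M_\sigma(\psi-\Psi)\|_\infty\le h^2,\qquad\int(\psi-\Psi)\varrho=O(h)\tag{7.2}$$
for every pair that is admissible at frequency $L$.

*Step 2: the test pairs.* Let $C_*$ be a large constant, and embed $X$ in a Euclidean space. Set
$$s=\min\big(1,\,C_*/\|d\mathcal M_\sigma\psi\|_{L^n}\big),\qquad\varphi=s\mathcal M_\sigma\psi,$$
$$b(x)=1+L^n\int_X\frac{|d\varphi(x')|}{(1+L^2|x-x'|^2)^n}\,dx'.$$
The admissibility bounds for $b$ follow from $\|d\varphi\|_{L^n}\le C_*$, the Young and Hölder inequalities, and differentiation of the kernel. Interpolation on a ball of radius $1/L$ gives, for $l'>|\alpha|$,
$$L^{-|\alpha|}|\partial^\alpha d\varphi|\le C\big(b+L^{-l'}\|\nabla^{l'}d\varphi\|_\infty\big)\le C\big(b+\mathcal N\sigma^{-1}t^{l'}\big).$$
For $l'$ large this is at most $Cb$. Hence $(\varphi,b)$ is admissible at frequency $L$.

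So are all the pairs $(\varphi_\kappa,b_\kappa)=(\varphi\circ\kappa^{-1},b\circ\kappa^{-1})$. Write $\varrho_\kappa$ and $J_\kappa$ for their densities and currents, and $J$ for the current of $(\varphi,b)$.

*Step 3: cancellation.* Let $u_\kappa=\Psi\circ\kappa-\mathcal M_\sigma\Psi$. Then $\mathbb Eu_\kappa=0$ and $\|du_\kappa\|_{L^n}\le CA_{j+1}$. Use (7.2), then Proposition 5.1(b) together with $\int\varrho_\kappa=0$ and Poincaré's inequality. This gives
$$\int(\psi-s^{-1}\varphi_\kappa)\varrho_\kappa=\int u_\kappa\,\kappa^*\varrho_\kappa+O(h)=\int\kappa^*J_\kappa\cdot du_\kappa+O(h^{1/2}A_{j+1}).$$

Now $\kappa^*J_\kappa$ is the current of the fixed pair $(\varphi,b)$ for the pulled-back symbol. The coefficients of that symbol differ from those of $p$ by $O(\sigma)$.

To compare the two currents, substitute $\xi=b\xi'$ in their definition. Then $ta$ becomes an elliptic polynomial in $\xi'$ with bounded coefficients. The current is $b^{n-1}$ times the sum of $\int(\chi(|a|^2)-1)\partial_{\xi'}\arg a\,d\xi'$ over a fixed large ball and a boundary integral of $\arg a$. Both terms are $O(t^{-2})$-Lipschitz in the coefficients of $ta$. Therefore
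$$|\kappa^*J_\kappa-J|\le C\sigma t^{-2}b^{n-1}.$$
Since $\mathbb E\int J\cdot du_\kappa=0$, Hölder's inequality yields
$$\Big|\mathbb E\int(\psi-s^{-1}\varphi_\kappa)\varrho_\kappa\Big|\le C(\sigma t^{-2}+h^{1/2})A_{j+1}\le Ch^{\epsilon_0/2}A_j\le Ch^{\epsilon_0/2}s^{-1}.$$

*Step 4: coercivity.* If $s<1$, then $\|d\varphi\|_{L^n}=C_*$. For $C_*$ large, convexity, (5.2) and Lemma 4.1 give
$$\int\varphi_\kappa\varrho_\kappa\ge\mathcal S_0(\varphi_\kappa,b_\kappa)-\mathcal S_0(0,b_\kappa)=F(z,\varphi_\kappa)+O(\varepsilon_h)\ge1.$$
So, whether $s<1$ or $s=1$,
$$\mathbb E\int(\psi-\varphi_\kappa)\varrho_\kappa\ge(s^{-1}-1)-Ch^{\epsilon_0/2}s^{-1}\ge-Ch^{\epsilon_0/2}.$$
Averaging (6.5) over $\kappa$ shows that some pair $(\varphi_\kappa,b_\kappa)$ has the required property. ∎

## 8. Proof of Theorem A

Define $c_0$ by $h^{3c_0}=t^{1/(2m)}$, and put $\mathcal E=h^{-n+3c_0}$. Let $z$ be good. Apply (5.2) to the pair from Proposition 7.1, first with $q=0$ and then with general $q$. Since $\mathcal S_q\ge0$ and $F\ge W$, we obtain
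$$\log\mathfrak m\ge(2\pi h)^{-n}(U+W)(z)-\mathcal E,\qquad\sup_{\|q\|_\infty\le h^2}|D(z,q)|\le e^{\mathcal E}\mathfrak m.\tag{8.1}$$

**From one potential to most.** Write $Z(w)=D(z,\sum w_je_j)/\mathfrak m=\sum c_\beta w^\beta$. The local Weyl bound gives $d\le Ch^{-nM}$ and $\|\sum w_je_j\|_\infty\le Ch^{-nM}\max|w_j|$. With $\rho_1=h^{nM+3}$, (8.1) and Cauchy's inequality give
$$|c_\beta|\rho_1^{|\beta|}\le e^{\mathcal E-|\beta|}.$$

Choose $\beta$ maximizing the left side. We have $\max_{|w_j|\le\rho}|Z|=1$ and $d\rho/\rho_1=O(h)$, so this maximum is at least $\frac12$. Hence $|\beta|\le\mathcal E+1$.

Let $Z_0$ be the Taylor polynomial of $Z$ of degree $\lfloor\mathcal N\rfloor$. On the polydisc of radius $\rho$ we have $|Z-Z_0|\le2e^{\mathcal E-\mathcal N}$. There, maximality of $\beta$ also gives
$$\Big|\frac{\partial^\beta Z_0}{\beta!}-c_\beta\Big|\le|c_\beta|\Big((1-\rho/\rho_1)^{-|\beta|-d}-1\Big)\le\frac{|c_\beta|}2.$$
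So $|\partial^\beta Z_0|\ge\frac14$ on that polydisc.

For a nonzero one-variable polynomial $\pi$ of degree at most $\mathcal N$, the inequality $|\pi'|>K|\pi|$ can hold only within $\mathcal N/K$ of a root. Condition on the other variables and use (1.1). For each derivative $\pi$ of $Z_0$ and each $j$, at the random point $w=\delta\alpha$,
$$\mathbb P\big(|\partial_j\pi|>K|\pi|\big)\le C\mathcal N^2/(K\delta).$$
Take $K=e^{4h^{-c_0}}$ and apply this to the $|\beta|$ successive derivatives leading from $Z_0$ to $\partial^\beta Z_0$. With probability at least $1-e^{-2h^{-c_0}}$ we get $|Z(\delta\alpha)|\ge\frac18K^{-|\beta|}$.

Put $u_h(z)=(2\pi h)^n\log|D(z,q)|$. By (8.1), for each good $z$ and with that probability,
$$u_h(z)\ge U(z)+W(z)-h^{c_0}.\tag{8.2}$$

**Convergence of the logarithmic potentials.** For $\|q\|_\infty\le h^2$, the functions $u_h$ are subharmonic and locally uniformly bounded above. By (5.2), they are bounded below at $z_0$. They are therefore uniformly bounded in $L^2$ on our disc.

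Applied to $q=0$, this shows that the points that are not good have area $O(h)$. By Fubini and Markov's inequality, with probability at least $1-e^{-h^{-c_0}}$, (8.2) holds outside a set of area $O(h)$. On this event, Cauchy–Schwarz gives
$$\int(U+W-u_h)_+\le Ch^{c_0}+Ch^{1/2}.$$

For each fixed smooth $\varphi$, the pair $(\varphi,1)$ is admissible. So (5.2) gives, for every $z$,
$$\limsup_{h\to0}\ \sup_{\|q\|_\infty\le h^2}u_h(z)\le U(z)+W(z).$$
By dominated convergence, $\int(u_h-U-W)_+\to0$ uniformly in $q$.

Thus, with the stated probability, $\|u_h-U-W\|_{L^1}$ on the disc is bounded by a deterministic $o(1)$. Finally,
$$\frac1{2\pi}\Delta u_h=(2\pi h)^n\sum_{\lambda\in\operatorname{Spec}(P+q)}\delta_\lambda,\qquad\frac1{2\pi}\Delta(U+W)=\mu_p.$$
This proves that $\mu_p\ge0$, and it proves the theorem for $f\in C_c^\infty$. Positivity of the measures extends the result to $f\in C_c$. ∎

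## References

[AM] M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. 157 (1993).

[B] N. Bertoni, *A probabilistic Weyl law for quantized tori with random potentials*, arXiv:2611.36359.

[BS] W. Bordeaux Montrieux, J. Sjöstrand, *Almost sure Weyl asymptotics for non-self-adjoint elliptic operators on compact manifolds*, Ann. Fac. Sci. Toulouse 19 (2010).

[D] J. Doyle, *Analysis of feedback systems with structured uncertainties*, IEE Proc. D 129 (1982).

[DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge Univ. Press, 1999.

[GS] D. Giandinoto, B. Shapiro, *Structured perturbations of tridiagonal twisted Toeplitz matrices*, arXiv:2604.20617.

[H] M. Hager, *Instabilité spectrale semiclassique d'opérateurs non-autoadjoints II*, Ann. Henri Poincaré 7 (2006).

[Hi] I. I. Hirschman, *The spectra of certain Toeplitz matrices*, Illinois J. Math. 11 (1967).

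[HN] N. Hatano, D. R. Nelson, *Localization transitions in non-Hermitian quantum mechanics*, Phys. Rev. Lett. 77 (1996).

[HS] M. Hager, J. Sjöstrand, *Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators*, Math. Ann. 342 (2008).

[LM] J.-L. Lions, E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications*, vol. III, Springer, 1973.

[S1] J. Sjöstrand, *Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations*, Ann. Fac. Sci. Toulouse 18 (2009); arXiv:0802.3584.

[S2] J. Sjöstrand, *Eigenvalue distribution for non-self-adjoint operators on compact manifolds with small multiplicative random perturbations*, Ann. Fac. Sci. Toulouse 19 (2010); arXiv:0809.4182.

[Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.

[SS] P. Schmidt, F. Spitzer, *The Toeplitz matrices of an arbitrary Laurent polynomial*, Math. Scand. 8 (1960).

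[V] M. Vogel, *Pseudospectra and eigenvalue asymptotics for disordered non-selfadjoint operators in the semiclassical limit*, arXiv:2410.04841.

[WSW] H.-Y. Wang, F. Song, Z. Wang, *Amoeba formulation of non-Bloch band theory in arbitrary dimensions*, Phys. Rev. X 14 (2024); arXiv:2212.11743.
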